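\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Assumption-Notation}[Theorem]{Assumption-Notation}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\hF}{\widehat{\mathcal{F}}}
\newcommand{\hB}{\hat{B}}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[On the bicanonical map in maximal Albanese dimension]{On the bicanonical map of varieties of maximal Albanese dimension: the degree and the involutions}
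\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the bicanonical map of every $n$-dimensional variety of general type and maximal Albanese dimension is, birationally, a composition of at most $n$ double covers. Thus its degree divides $2^n$, and this is sharp. The map separates the points of a general Albanese fiber, and it fails to be birational exactly when the variety is fibered by varieties with a bicanonical involution acting as $-1$ on $1$-forms. We also disprove the ``standard case'' conjecture of Barja, Lahoz, Naranjo and Pareschi.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$, of general type and of maximal Albanese dimension (m.A.d.). Its tricanonical map is birational (\cite{CH}, \cite{JLT}), and the question is what its bicanonical map $\phi$ can be. One calls $X$ \emph{primitive} if the cohomological support loci $V^i(\omega_X)$, $i>0$, are finite. Surfaces are studied in \cite{CCM} and \cite{CM}. In arbitrary dimension, the following is known when $\phi$ is not birational.
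\begin{itemize}
\item[I] If $X$ is primitive and $q(X)>n$, then $X$ is birational to a theta divisor (Barja, Lahoz, Naranjo and Pareschi \cite{BLNP}).
\item[II] The Albanese image is fibered by subvarieties of codimension at most one in abelian subvarieties (Lahoz \cite{La}). This is no restriction if $q(X)=n$.
\item[III] If $q(X)=n$ and $\Alb(X)$ is simple, then $\chi(\omega_X)=1$ and $\phi$ separates the points of a general Albanese fiber. Moreover $\deg\phi\le 2^r$, where $r$ counts the components of a certain divisor on $\Pic^0(X)$ (Zhang \cite{Zh}).
\end{itemize}
The number $r$ is not bounded in \cite{Zh}. Zhang expects degree $2$ in his situation, and suggests that for primitive varieties $\deg\phi$ should be bounded in terms of the factors of $\Alb(X)$.

We treat all $X$, with no assumption on primitivity, on the Albanese variety or on $\chi(\omega_X)$, which may vanish.

\begin{Theorem}\label{main}
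Let $X$ be a smooth projective $n$-fold of general type and of m.A.d. Let $s$ be the number of simple isogeny factors of $\Alb(X)$, counted with multiplicity.
\begin{itemize}
\item[(i)] The bicanonical map $\phi$ is generically finite. Birationally it is a composition of $\nu\le\min\{n,2s\}$ double covers. In particular $\deg\phi$ divides $2^n$.
\item[(ii)] For every generically finite morphism $h$ from $X$ to an abelian variety, $(h,\phi)$ is birational onto its image.
\item[(iii)] The map $\phi$ is not birational if and only if $X$ has a fibration, possibly over a point, whose general fiber $F$ has the following property: the bicanonical map of $F$ factors through a nontrivial birational involution acting as $-1$ on $H^0(F,\Omega^1_F)$.
\end{itemize}
\end{Theorem}

Products of curves of genus $2$ attain the degree $2^n$. In the introduction of \cite{BLNP} it is conjectured that a non-primitive $X$ with non-birational $\phi$ \emph{presents the standard case}, that is, is fibered by primitive varieties with non-birational bicanonical map. Part (iii) is a substitute for this conjecture, which fails.

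\begin{Theorem}\label{counter}
For every $n\ge3$ there is a non-primitive $n$-fold of m.A.d., with ample canonical bundle, which does not present the standard case and whose bicanonical map is a non-Galois cover of degree $4$.
\end{Theorem}

As in \cite{BLNP} and \cite{Zh}, we study the divisor $V_x$ of those $\alpha$ for which $x$ is a base point of $|\omega\otimes\alpha|$. The difficulty is to control its components. The main new point is that the relevant Fourier--Mukai transforms are integrally closed (Lemma \ref{closed}), so that components coming from different points $x$ can be recombined.

Section \ref{tool} proves this lemma and constructs a quotient of $X$ of one of three basic types. Sections \ref{base} and \ref{forms} study $V_x$, first by recombination and then through twisted holomorphic forms. Section \ref{bic} proves the theorems. The appendix contains an inequality for the irregularity.

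\medskip
\textbf{Conventions:} Generically finite means generically finite onto the image. A fibration is a dominant rational map with irreducible general fiber, and we pass freely to smooth models. We write $\hB=\Pic^0(B)$ for an abelian variety $B$, $\PP$ for the Poincar\'e bundle and $\PP_p=\PP|_{\{p\}\times\hB}$. For a divisor $W\subset\hB$ we put $-W=(-1)^*W$. Pull-backs of $\alpha\in\hB$ are again written $\alpha$. They carry a unitary flat connection $\nabla$, for which global holomorphic $\alpha$-valued forms are closed. The field $\KK_X\subset\C(X)$ is generated by the ratios of bicanonical sections.

\section{Definitions and technical results}\label{tool}

\subsection{Canonical summands}
We use GV, M-regular and $IT^0$ sheaves as in \cite{PP1}. For a GV-sheaf $\F$ on $B$, the object $\hF=R\mathcal{H}om(R\Phi_{\PP}\F,\OO_{\hB})$ is a sheaf with fibers $H^0(\F\otimes\alpha)^*$. It is torsion free exactly when $\F$ is M-regular, and then $\F$ is continuously globally generated. Mukai's equivalence \cite{Mu} gives
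\begin{equation}\label{hom}
\mathrm{Hom}(\F,\C(p))=H^0(\hB,\hF\otimes\PP_p)\qquad(p\in B).
\end{equation}
A \emph{canonical summand} on $B$ is a direct summand of $h_*\omega_S$, for a morphism $h:S\to B$ with $S$ smooth and projective.

\begin{Theorem}[\cite{CJ}, \cite{PPS}; \cite{GL}, \cite{Si}]\label{cj}
A canonical summand $\G$ is a finite sum $\bigoplus\alpha_i\otimes p_i^*\F_i$, where $p_i:B\to B_i$ is a quotient with connected kernel, $\F_i$ is M-regular and $\alpha_i$ is torsion. The loci $\{\alpha: h^j(\G\otimes\alpha)\ge m\}$ are finite unions of torsion translates of abelian subvarieties.
\end{Theorem}

In particular $\G$ is generated by the sections of its twists $\G\otimes\alpha$. The terms with $B_i=B$ form the \emph{M-regular part} of $\G$, whose transform is $\widehat\G$ modulo torsion.

The next proof uses the linearity of the derivative complex of \cite{GL}; its use as a linear resolution goes back to \cite{LP}.

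\begin{Lemma}\label{closed}
Let $\F$ be an M-regular canonical summand. The associated subvarieties $Z$ of $\hF^{**}/\hF$ are translates of abelian subvarieties of codimension at least $2$. Let $R_Z$ be the valuation ring of the order of vanishing along $Z$. A local section of $\hF^{**}$ lies in $\hF$ provided it lies in $R_Z\cdot\hF$ for each of these $Z$ meeting its domain.
\end{Lemma}
\begin{proof}
The statement passes to direct summands, so let $\F$ be the M-regular part of $h_*\omega_S$. Take flat coordinates $t$ at $\alpha\in\hB$. By \cite[Thm. 3.2]{GL}, the dual of $R\Phi_{\PP}Rh_*\omega_S$ is represented near $\alpha$ by the derivative complex
$$L_j=H^{\dim S-j}(S,\alpha^{-1})\otimes\OO,$$
whose differentials are cup products and are linear in $t$. So $\hF$ is induced near $\alpha$ by the graded $\C[t]$-module $M=H_0(L)/\text{torsion}$. By Koll\'ar's splitting of $Rh_*\omega_S$ \cite{Ko1} and Theorem \ref{cj}, the map $L\to M$ has a right inverse in the derived category of the local ring. Thus $\mathrm{Tor}_j(M,\C)$ is a quotient of $L_j\otimes\C$ and sits in degree $j$. In other words, $M$ has a linear resolution.

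The associated primes of $M^{**}/M$ are homogeneous. So each $Z$ is a cone at each of its points, hence a translate of an abelian subvariety.

Let $e$ be a section of $\hF^{**}$ not in $\hF$. A component $Z$ of the support of its class is an associated subvariety. Take $\alpha\in Z$ general, with $Z=\{t_1=\dots=t_c=0\}$. The numbers $h^j(S,\alpha^{-1})$ are locally constant along $Z$, so the differentials involve only $t_1,\dots,t_c$. Hence $M$ is extended from a $\C[t_1,\dots,t_c]$-module $M_0$ with a linear resolution. The class of $e$ is a nonzero element of $H^1_{\mathfrak m}(M_0)\otimes\OO_{Z,\alpha}$. As $M_0$ is $0$-regular, $H^1_{\mathfrak m}(M_0)$ lives in negative degrees. So $e$ has negative order along $Z$, whereas the generators of $M$ have order $0$. Thus $e\notin R_Z\cdot\hF$.
\end{proof}

\subsection{Basic quotients}

\begin{Definition}
A \emph{basic variety} is a smooth projective variety $Y$ of positive dimension, with generically finite Albanese map $b:Y\to B$ and line bundles $K^+,K^-$, of one of the following types.
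\begin{itemize}
\item[(I)] $K^\pm=\omega_Y$, and $b(Y)$ is invariant under no nonzero abelian subvariety. Then $\F^\pm=b_*\omega_Y$ is M-regular by Theorem \ref{cj}.
\item[(II)] $K^\pm=\omega_Y$ and $b_*\omega_Y=\OO_B\oplus\F^\pm$, where the kernel $\F^\pm$ of the trace is nonzero and M-regular.
\item[(III)] $b$ is birational, and $\F^\pm=b_*K^\pm$ are M-regular canonical summands.
\end{itemize}
The field $\LL_Y\subset\C(Y)$ is generated by the ratios of all products $s^+s^-$, where $s^\pm\in H^0(K^\pm\otimes\alpha^{\pm1})$ and $\alpha\in\hB$.
\end{Definition}

\begin{Proposition}\label{quot}
Let $X$ be of general type and of m.A.d., with Albanese map $a:X\to A$. There is an abelian subvariety $A_1\subsetneq A$ leaving $a(X)$ invariant, such that the Stein factorization $f:X\to Y$ of $X\to B=A/A_1$ has the following properties.
\begin{itemize}
\item[(i)] $Y$ is basic and $\Alb(Y)=B$. It has type (I) exactly when $a$ is not surjective.
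\item[(ii)] $\LL_Y\subset\KK_X$.
\item[(iii)] $H^0(2K_X)\to H^0(2K_F)$ is surjective for a general fiber $F$ of $f$.
\end{itemize}
\end{Proposition}
\begin{proof}
(i) Whenever $a(X)$ is $A_1$-invariant, $F$ maps onto a translate of $A_1$, so $\Alb(Y)=B$. If $a$ is not surjective, take for $A_1$ the identity component of the stabilizer of $a(X)$.

Suppose $a$ is surjective. By Serre duality, the only torsion line bundle splitting off $a_*\omega_X$ is one copy of $\OO_A$. Since $\deg a>1$, there is a summand $\alpha_0\otimes p^*\F$ as in Theorem \ref{cj}, with $p:A\to B$ and $\dim B>0$. Choose it with $\dim B$ minimal, and put $A_1=\ker p$. The trace of $X\to Y\times_BA$ splits $p^*b_*\omega_Y$ off $a_*\omega_X$. If $\deg b>1$, minimality shows that $Y$ has type (II).

Suppose $\deg b=1$. The top direct image of $\omega_X\otimes\alpha_0^{-1}$ on $B$ has $\F$ as a summand, while that of $\omega_X$ is $\OO_B$. So $\alpha_0|_F$ is trivial and $\alpha_0\notin\hB$. After changing $\alpha_0$ by a torsion point of $\hB$, its order $m>1$ equals its order modulo $\hB$. Let $A'\to A$ and $X'\to X$ be the associated \'etale $\mu_m$-covers, and $Y'$ the Stein factorization of $X'\to B$. Then $Y'\to B$ is generically a $\mu_m$-cover. Let $\F^{(i)}$ be the eigensheaves of the direct image of $\omega_{Y'}$; they have rank one. The equivariant trace of $X'\to Y'\times_BA'$ splits $\alpha_0^i\otimes p^*\F^{(i)}$ off $a_*\omega_X$. By Theorem \ref{cj} and minimality, $\F^{(\pm1)}$ are M-regular. On a model of $Y$ over which the branch divisor has normal crossings, the corresponding eigensheaves are line bundles $K^\pm$. So $Y$ has type (III).

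(ii) In types (I) and (II), put $X'=X$ and $Y'=Y$. Fix a holomorphic form on $A$ restricting to a volume form on $A_1$. Wedging with it turns $s^\pm$ into twisted canonical forms on $X'$. Their product is invariant, so it descends to $X$.

(iii) Write $f$ also for $X'\to Y'$. By \cite[Lemma 7.3]{Vi1} we may assume that the divisors with image of codimension at least $2$ in $Y'$ are exceptional over a fixed smooth model of $X'$. Koll\'ar \cite{Ko2} proved that pluricanonical direct images are big for fibrations of maximal variation with fibers of general type. Combined with Viehweg's reduction to maximal variation and base change (\cite[Secs. 3, 6]{Vi1}, \cite[Thm. 3.5]{Vi2}; see also \cite{Fu}), this gives the following. For $u$ large and divisible, there are $v>0$ and a finite flat cover $\tau$ of the complement of a closed subset of codimension at least $2$ in $Y'$, such that $\Sym^v\tau^*f_*\omega_{X'/Y'}^{u}$ is generically generated by global sections.

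The norm of a general section gives an effective $\mathbb Q$-divisor $\Delta\sim_{\mathbb Q}K_{X'/Y'}+E$, with $E$ integral, effective, vertical and exceptional. On a general fiber, $\Delta|_F$ is an average of divisors $D/uv$, each $D$ general in the system spanned by $\Sym^vH^0(uK_F)$. By H\"older's inequality, $\mathcal J(\Delta|_F)\supset\mathcal J(\|K_F\|)$. So all bicanonical sections of $F$ lie in this ideal (\cite[Sec. 11.1]{Laz}). By the cyclic covering trick on a log resolution,
$$(bf)_*\big(\OO(K_{X'}+K_{X'/Y'}+E)\otimes\mathcal J(\Delta)\big)$$
is a canonical summand. Its fiber at a general point of its support is $\bigoplus_yH^0(2K_{F_y})$, where $y$ runs over the preimages in $Y'$. By Theorem \ref{cj}, this space is spanned by finitely many sections $t_j$, twisted by elements $\alpha_j^{-1}\in\hB$.

Choose nonzero $s_j\in H^0(K^+\otimes\alpha_j)\subset H^0(\omega_{Y'}\otimes\alpha_j)$, which is possible because $\chi(\F^+)>0$. Then $t_jf^*s_j\in H^0(2K_{X'}+E)=H^0(2K_{X'})$. This proves (iii) in types (I) and (II). In type (III) the $s_j$ all have the same character, so these products span the whole direct sum. Taking $\mu_m$-invariants finishes the proof.
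\end{proof}

\section{The base divisor}\label{base}

\begin{Assumption-Notation}\label{not}
Let $Y$ be smooth and projective, $\hB\subset\Pic^0(Y)$ an abelian subvariety and $g:Y\to B$ the induced map. Let $K$ be a line bundle such that $g_*K$ is a canonical summand with M-regular part $\F\ne0$. Assume that $\hB$ is an irreducible component of $\{\gamma\in\Pic^0(Y): h^0(K\otimes\gamma)\ge\chi(\F)\}$.
\end{Assumption-Notation}

By (\ref{hom}), evaluation at $x\in Y$ defines, up to a scalar, a section $e_x$ of $\hF\otimes\PP_{g(x)}$. The $e_x$, for $x$ in any dense open set, generate $\hF$ after local trivialization of the twists. Let $\V\subset Y\times\hB$ be the part of the relative base divisor of the systems $|K\otimes\alpha|$ that dominates both factors. For general $x$, its fiber $V_x$ is the divisorial zero locus of $e_x$.

The first lemma adapts \cite[Sec. 5]{BLNP} and \cite[Sec. 4.3]{Zh}.

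\begin{Lemma}\label{split}
The divisor $\V$ is reduced. If $\V^1,\dots,\V^l$ are its components, there are decompositions
$$B=B_0\times\dots\times B_l,\qquad \hF^{**}=\mathcal M\boxtimes\OO(D_1)\boxtimes\dots\boxtimes\OO(D_l)$$
with $e_x=m_x\otimes\theta_x^1\otimes\dots\otimes\theta_x^l$. For $k\ge1$ we have $B_k\ne0$, the divisor $D_k$ on $\hB_k$ is ample, and $\V^k$ is the pull-back of the family $V^k_x=\mathrm{div}\,\theta^k_x\in|\OO(D_k)\otimes\PP_{g_k(x)}|$.
\end{Lemma}
\begin{proof}
Write $\V=\sum\V^k$, allowing repetitions for now. Up to translation, $\alpha\mapsto\OO(\V^k_\alpha)$ is a homomorphism $\epsilon_k:\hB\to\Pic^0(Y)$. A general $\V^k_\alpha$ is a fixed divisor, so it is determined by $\epsilon_k(\alpha)$, and $\epsilon_k\neq0$.

Write $|K\otimes\alpha|=\V_\alpha+|M_\alpha|$. For general $\alpha,\beta$, replacing $\V^k_\alpha$ by $\V^k_\beta$ embeds this system in $|K\otimes\gamma|$, where $\gamma=\alpha\,\epsilon_k(\beta\alpha^{-1})$. By \ref{not}, $\epsilon_k(\hB)\subset\hB$. Then $\gamma$ is general in $\hB$ and the embedding is onto. Comparing fixed parts gives
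$$\V^k_\beta+\sum_{j\ne k}\V^j_\alpha=\sum_j\V^j_\gamma.$$
Take $\beta$ close to $\alpha$ and follow the components by continuity. We find that there are no repetitions, that $\V^k_\gamma=\V^k_\beta$, and that $\V^j_\gamma=\V^j_\alpha$ for $j\ne k$. So the $\epsilon_k$ are orthogonal idempotents. Together with $\epsilon_0=1-\sum\epsilon_k$ they decompose $\hB$.

The class of $M_\alpha$ depends only on $\epsilon_0(\alpha)$. The see-saw principle now gives the decomposition of $\hF^*=p_{2*}(K\otimes\PP)=p_{2*}(K\otimes\PP(-\V))$, and that of $e_x$. Finally, $\V^k_\alpha$ determines $\epsilon_k(\alpha)$. So $V^k_x$ is invariant under no nonzero abelian subvariety of $\hB_k$, and is ample.
\end{proof}

Let $r_k$ be the number of components of a general $V^k_x$. Monodromy permutes them transitively, so they are general members of one irreducible complete family $\W_k$ of divisors on $\hB_k$. Let $u:\W_k\to B_k$ be the class map, normalized so that the values on the components of $V^k_x$ add up to $g_k(x)$. Let $I_k$ be the ideal generated by the $\theta^k_x$, and $Z_k\subset\hB_k$ its zero set. This is the base locus of $\W_k$.

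\begin{Lemma}\label{mix}
\begin{itemize}
\item[(i)] Let $x$ be general. If $\theta^k_x$ is replaced in $e_x$ by the equation of a sum of $r_k$ members of a suitable dense open subset of $\W_k$, the result is again a section of a twist of $\hF$.
\item[(ii)] $\hF=I_k(D_k)\boxtimes\mathcal E$ for a sheaf $\mathcal E$ on $\prod_{j\neq k}\hB_j$.
\item[(iii)] Each component $Z'$ of $Z_k$ is a translate of an abelian subvariety of codimension at least $2$. At its general point, $I_k=I_{Z'}^N$ with $N\ge r_k$.
\end{itemize}
\end{Lemma}
\begin{proof}
General members of $\W_k$ have the same order along each of the finitely many subvarieties in Lemma \ref{closed}. This gives (i). Applying (i) to the components of a second divisor $V^k_{x'}$ gives (ii). In (iii), let $N$ be the order of a general $\theta^k_x$ along $Z'$. It is a positive multiple of $r_k$, and $I_k\subset I_{Z'}^N$. The rest follows from Lemma \ref{closed}.
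\end{proof}

\begin{Proposition}\label{two}
Suppose $g$ is surjective and a general $V_x$ depends only on $g(x)$. Then $r_k\le2$ for all $k$. If $r_k=2$, then $\W_k$ is birational to a curve $C$ of genus $2$ and $B_k=J(C)$. Moreover, for some $\gamma\in\hB$, a subsystem of $|K\otimes\gamma|$ defines the map $Y\dashrightarrow\Sym^2C\to\Sym^2\mathbb P^1$ given by $V^k_x$ and $|K_C|$.
\end{Proposition}
\begin{proof}
Put $r=r_k$ and assume $r\ge2$. For general $p\in B$, (\ref{hom}) shows that $H^0(\hF\otimes\PP_p)$ is spanned by the $e_x$ with $g(x)=p$. These all have the same factor $\theta^k_x$. By Lemma \ref{mix}(i), a sum of $r$ general members of $\W_k$ is therefore determined by its class. So if $C$ is a smooth model of $\W_k$, the sum map $\Sym^rC\to B_k$ is birational.

If $\dim C\ge2$, then $C^r\to B_k$ is \'etale over the complement of a set of codimension $2$. By purity, its Stein factorization is an \'etale $\mathfrak S_r$-cover. This is impossible, since $\mathfrak S_r$ has fixed points on $C^r$. Hence $C$ is a curve of genus $r$ and $B_k=J(C)$.

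The members of $\W_k$ through $\alpha\in\hB_k=\Pic^0(C)$ form a divisor in $|L\otimes\alpha|$, for a fixed line bundle $L$ on $C$. The induced divisor on $\Sym^rC$ pulls back to $\V^k_\alpha$. As $\V^k_\alpha$ does not move linearly, $h^0(L\otimes\alpha)=1$ for general $\alpha$, so $\deg L=r$.

If $\gamma\in\hB$ has $k$-th coordinate $\alpha$, then $H^0(K\otimes\gamma)$ contains the product of $\Sym^rH^0(L\otimes\alpha)$ with a space of sections of dimension $\chi(\F)$. Thus $h^0(K\otimes\gamma)>\chi(\F)$ whenever $L\otimes\alpha$ lies in the Brill--Noether locus $W^1_r=K_C-W_{r-2}$. For $r\ge3$ this locus lies in no translate of a proper abelian subvariety, contradicting Theorem \ref{cj}. So $r=2$, and $L\otimes\alpha=\omega_C$ gives the last assertion.
\end{proof}

\section{Twisted holomorphic forms}\label{forms}

In this section $b:Y\to B$ is generically finite and satisfies the conditions of type (I) or (II), but it need not be the Albanese map. Put $d=\dim Y$ and $\F=\F^+$. Let $T\subset B$ be a nonzero abelian subvariety and $G$ a general fiber of $Y\to B/T$.

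In type (II), the restriction of $\F$ to a general translate $p+T$ is a summand of $b_*\omega_G$, so it is GV. Its transform is the direct image of $\hF\otimes\PP_p$ under $\hB\to\hat T$, which is torsion free. So the restriction is M-regular. By Serre duality, $G$ is connected and $\hat T\to\Pic^0(G)$ is injective. Thus $G\to T$ again satisfies the conditions of type (II).

\begin{Lemma}\label{tw}
Let $Z\subset\hB$ be a translate of $\Pic^0(B/T)$, with $c=\dim T\ge2$. Suppose that $\hF\cong(I_Z^N)^{\oplus\rho}$, $N\geq1$, near a general point $\alpha\in Z$. In type (II) assume $\alpha\ne\OO$. Let $\omega$ be a $c$-form on $B$ restricting to a volume form on $T$.
\begin{itemize}
\item[(i)] There are injective linear maps
\begin{align*}
\Sym^{N-1}\Lie T&\to H^0(\Omega_Y^{d-c+1}\otimes\alpha),& P&\mapsto w_P,\\
\Sym^{N}\Lie T&\to H^0(\omega_Y\otimes\alpha),& Q&\mapsto s_Q,
\end{align*}
with $w_P\wedge\iota_\xi\omega=s_{P\xi}$ for $\xi\in\Lie T$, and $w_P\wedge H^0(\Omega^1_{B/T})=0$.
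\item[(ii)] In type (I), $\dim G=c-1$ and $N=1$.
\item[(iii)] In type (II), dividing $w_P$ by a volume form of $B/T$ gives a twisted $1$-form $\eta_P$ on $G$. If $N\ge2$, the $\eta_P$ are not all proportional at a general point.
\end{itemize}
\end{Lemma}
\begin{proof}
(i) The derivative complex of $Y$ at $\alpha$ is a minimal resolution of $\hF$. Let $E=H^{0,1}(T)$ be the normal space to $Z$. The minimal resolution of the $N$-th power of the maximal ideal of $\Sym E^*$ has as $j$-th space of generators the image of the Koszul map
$$\textstyle\bigwedge^{j+1}E^*\otimes\Sym^{N-1}E^*\to\bigwedge^{j}E^*\otimes\Sym^{N}E^*,$$
and its differentials are contractions \cite{BE}. The last space is $\Sym^{N-1}E^*$. The action of $\bigwedge^{c-1}E\cong E^*$ on it is multiplication into $\Sym^NE^*$. By uniqueness of minimal resolutions, the cup product module $H^{0,\bullet}(Y,\alpha^{-1})$ is a sum of $\rho$ copies of this module, and $H^{0,1}(B/T)$ acts by zero. Take one copy and apply complex conjugation.

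(ii) and (iii). The form $w_P$ is generically divisible by a top form of the image of $Y$ in $B/T$, so $\dim G\ge c-1$. In type (I) equality holds, because $b(Y)$ is not $T$-invariant. In that case all $w_P$ are proportional.

It remains to exclude, in either type, that $N\ge2$ and all $w_P$ are proportional. Their common kernel is then a hyperplane $\{\ell=0\}$ in $\Lie T$, varying with the point of $Y$. As the $w_P$ are closed, these hyperplanes define a foliation, and the ratios $w_P/w_{P'}$ are constant along its leaves. For $0\neq P_0\in\Sym^{N-2}\Lie T$, computing $s_{P_0\xi\xi'}$ in two ways gives
$$\ell(\xi)/\ell(\xi')=w_{P_0\xi}/w_{P_0\xi'}.$$
So the hyperplane is constant along each leaf, and the leaves are linear in $B$. It is not constant on $Y$, because $s_{P\xi}\ne0$ for $P,\xi\ne0$. At a very general point it is therefore not the Lie algebra of an abelian subvariety, and the image of the leaf is Zariski dense in a translate of $T$. This is absurd in type (I).

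In type (II), such a leaf is dense in $G$. So on $G$ we can write $\eta_P=h\ell$, with $\ell$ a constant $1$-form and $h$ a rational section of $\alpha|_G$ that is flat along the leaves. Since $\alpha|_T$ is torsion by Theorem \ref{cj}, a power of $h$ is a constant function. Hence $\alpha|_G$ is trivial, and so is $\alpha|_T$. Along $G$, a general $s_{P\xi}$ is then a nonzero constant multiple of the pull-back of a volume form of $B$. Its trace is a nonzero section of $\alpha$ on $B$, a contradiction.
\end{proof}

\begin{Corollary}\label{typeI}
Let $Y$ be basic of type (I), and apply Section \ref{base} to $\omega_Y$ and $b$. Then $r_k=1$ for all $k$. There are abelian subvarieties $T_k\subset B_k$, of dimension $c_k\ge2$, such that $Y\to B/T_k$ has general fibers of dimension $c_k-1$. In particular $l\le\dim Y$.
\end{Corollary}
\begin{proof}
If $Z_k=\emptyset$, Lemma \ref{mix}(ii) makes $\F$ an exterior product having a vector bundle on $B_k$ as a factor. Then $b(Y)$ is $B_k$-invariant, which is excluded. So $Z_k$ has a component $Z'$. Apply Lemmas \ref{mix}(iii) and \ref{tw}(ii) to $Z'\times\prod_{j\ne k}\hB_j$. At a general point, the tangent spaces to the $l$ fibers are independent, as they lie in different factors of $\Lie B$.
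\end{proof}

\section{The bicanonical map}\label{bic}

\subsection{Conjugate points on a basic variety}
Let $Y$ be basic and $\LL=\LL_Y$. Section \ref{base} applies to $K^\pm$ with $g=b$, and we omit the superscript $+$. Call two general points $x,y$ \emph{conjugate} if the products defining $\LL$ do not separate them. Then there is a constant $\kappa\neq0$ such that
\begin{equation}\label{conj}
e_y(\alpha)\otimes e^-_y(\alpha^{-1})=\kappa\,e_x(\alpha)\otimes e^-_x(\alpha^{-1})\qquad\text{for all }\alpha\in\hB.
\end{equation}
We write $\LL(V^k)$ for the field obtained by adjoining the coordinates of the divisor $V^k_x$, regarded as functions of $x$.

\begin{Lemma}\label{gen}
The divisor $Q_x=V_x+(-1)^*V^-_x$ and the coordinate $b_0(x)\in B_0$ are defined over $\LL$. Moreover $\C(Y)=\LL(V^1,\dots,V^l)$, and this is a finite extension of $\LL$.
\end{Lemma}
\begin{proof}
By (\ref{conj}), $Q_y=Q_x$ and $e_y=\lambda e_x$, where $\lambda$ is a rational section of $\PP_{b(y)-b(x)}$ with divisor $V_y-V_x$. So $b_0(y)=b_0(x)$, and there are finitely many possibilities for $V_y$.

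If $V_y=V_x$, then $b(y)=b(x)$, and evaluation at $x$ and at $y$ are proportional functionals on $\F$. For $x\neq y$ this can only happen in type (II) with $\deg b=2$. In that case, divide a nonzero section of $\F$ by the pull-back of a volume form of $B$. The quotient lies in $\LL$ and takes opposite nonzero values at $x$ and $y$. Hence $x=y$.
\end{proof}

Call $k$ \emph{active} if $V^k$ is not defined over $\LL$. In types (I) and (II), $V^k_y$ arises from $V^k_x$ by replacing some components $W$ by $-W$, as in \cite[Sec. 4.4]{Zh}. If $V^k_x$ and $-V^k_x$ share a component, they coincide by monodromy, and $k$ is not active. So for active $k$ they have $2r_k$ distinct components in all. The Galois group over $\LL$ permutes these transitively, and therefore $Z_k=-Z_k$.

\begin{Proposition}\label{nonempty}
In type (II), if $k$ is active and $Z_k\ne\emptyset$, then $r_k\le2$.
\end{Proposition}
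\begin{proof}
Suppose $r=r_k\ge3$. The exponents $N$ in Lemma \ref{mix}(iii) are then at least $3$.

\underline{Case 1}: $Z_k$ has a component $Z'$ of positive dimension.

Write $Z=Z'\times\prod_{j\ne k}\hB_j$ as a translate of $\Pic^0(B/T)$ by a torsion point $\alpha_1$, with $T\subsetneq B_k$. Near a general point of $Z$, the function $h^0(\omega_Y\otimes\alpha)$ jumps exactly along $Z$. So \ref{not} holds for $\omega_Y\otimes\alpha_1$ and $Y\to B/T$. Let $\mathcal U\subset Y\times Z$ be the resulting base divisor.

We claim that $U_x$ depends only on the image of $x$ in $B/T$. Let $\mathcal U^j$ be a component. Take general $\alpha,\gamma\in Z$ differing only in the corresponding factor of Lemma \ref{split}, and a rational section $h$ of $\gamma\alpha^{-1}$ with divisor $\mathcal U^j_\gamma-\mathcal U^j_\alpha$. At the generic points of $\mathcal U^j_\alpha$, the map $b$ is \'etale and the coefficients $s_{P\xi}$ of $w_P$ vanish. So $hw_P$ is holomorphic. Both $w_P$ and $hw_P$ are closed, whence $\nabla h\wedge\eta_P=0$ on a general fiber $G$. By Lemma \ref{tw}(iii), $\nabla h=0$ on $G$. Thus $G$ misses $\mathcal U^j_\alpha$, which proves the claim. By Proposition \ref{two}, each monodromy orbit of components of $U_x$ has at most two elements.

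For general $W\in\W_k$, let $\tau_W$ be the leading term of its equation along $Z'$. This is a section of $\OO(W)|_{Z'}$ tensored with a symmetric power of the trivial conormal bundle. On a fixed dense open subset of $Z$, the $k$-th factor of $e_x|_Z$ is $\tau_x=\prod\tau_{W_j}$, where $V^k_x=W_1+\dots+W_r$. Suppose the zero locus of $\tau_W$ contains a divisor moving with $W$. As $U_x$ is reduced, we get an orbit with at least $r$ elements, which is impossible. So the divisorial zero locus of $\tau_x$ is independent of $x$.

If $y$ is conjugate to $x$, then (\ref{conj}) along $Z$ gives $\tau_y=\lambda\tau_x$, for a rational section $\lambda$ of $\PP_{b_k(y)-b_k(x)}|_{Z'}$. It has no zeros or poles, so $b_k(y)\equiv b_k(x)$ modulo $T$. On the other hand, by transitivity the sum $\sum_yV^k_y$ over all conjugates is a multiple of $V^k_x+(-V^k_x)$, whose class is constant. So $\sum_yb_k(y)$ is constant. Hence $b_k$ is constant modulo $T$, contradicting the surjectivity of $b$.

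\underline{Case 2}: $Z_k$ is finite.

Let $G$ be a general fiber of $Y\to B/B_k$. Put $c=\dim G\ge2$ and $\rho=\chi(\omega_G)>0$. By Lemma \ref{mix}(ii), the M-regular part of $b_*\omega_G$ has transform $I_k(D_k)^{\oplus\rho}$. The resolution described in Lemma \ref{tw} shows that at $\alpha\in Z_k$ it contributes
$$\rho\binom{N+c-2}{c-1}\ \ge\ \rho\,\frac{c(c+1)}2$$
to $h^0(\Omega^1_G\otimes\alpha)$. If the origin lies in $Z_k$, then $q(G)>c(\rho+1)$, contradicting Theorem \ref{ineq}. So it does not. Hence $p_g(G)=\rho+1$, and all holomorphic forms of degree less than $c$ on $G$ come from $B_k$. Fix $\alpha\in Z_k$, and recall that $\alpha^{-1}\in Z_k$.

Suppose $c\ge3$. Take $\eta=\eta_P\ne0$ in $H^0(\Omega_G^1\otimes\alpha)$. By Lemma \ref{tw}(iii), there is $\eta'\in H^0(\Omega^1_G\otimes\alpha^{-1})$ with $\eta\wedge\eta'\ne0$. This $2$-form is constant, so $\eta$ lies pointwise in a fixed plane of constant $1$-forms. Then $s_{P\xi}=0$ for some $\xi\ne0$, a contradiction.

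Suppose $c=2$. The \'etale cover $G'$ defined by $\alpha$ has at most countably many pencils of genus at least $2$. By Lemma \ref{tw}(iii), a very general $\eta'\in H^0(\Omega^1_G\otimes\alpha^{-1})$ comes from none of them. By the Castelnuovo--de Franchis theorem, the kernel of
$$\wedge\,\eta':H^0(\Omega^1_G\otimes\alpha)\to H^0(\omega_G)$$
is contained in the line spanned by $\eta'$ on $G'$. But it has dimension at least $3\rho-(\rho+1)$. So $\rho=1$ and $\alpha^2=\OO$, and then $\chi(\omega_{G'})=2$ and $q(G')\ge5$. By Beauville's inequality $p_g\ge2q-4$ and its equality case \cite{Be}, the minimal model of $G'$ is a product of curves of genera $2$ and $3$. The covering involution is free, so it acts freely on the second factor. Thus $G$ maps onto a curve of genus $2$. This is impossible, as $G$ has m.A.d. and $q(G)=2$.
\end{proof}

When $Z_k$ is empty we do not bound $r_k$. Instead we show that the components can only change sign together.

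\begin{Proposition}\label{empty}
In type (II), let $\LL\subset\LL'\subsetneq\C(Y)$, and let $J$ be the set of $k$ for which $V^k$ is not defined over $\LL'$. Suppose $Z_k=\emptyset$ for all $k\in J$. Then for some $k\in J$, the only conjugates of $V^k$ over $\LL'$ are $\pm V^k$.
\end{Proposition}
\begin{proof}
Put $B'=\prod_{k\in J}B_k$, $\delta=\dim B'$ and $m=\deg b$. Let $H_k$ be the ample rational class on $B_k$ that pulls back to $D_k$ under the polarization isogeny of $D_k$, and let $H=\sum_{k\in J}H_k$. By \cite[Prop. 3.11]{Mu}, the dual of the Fourier--Mukai transform of $\OO(D_k)$ has slope $H_k$, and its twist by $-H_k$ is nef. Replacing $D_k$ by $D_k/r$ replaces $H_k$ by $rH_k$.

Let $G$ be a general fiber of $Y\to B/B'$. Lemma \ref{mix}(ii) gives $c_1(b_*\omega_G)=(m-1)H$. The Riemann--Hurwitz formula over a general complete intersection curve in $B'$ then yields
\begin{equation}\label{upper}
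K_G\cdot(b^*H)^{\delta-1}=2(m-1)H^\delta<2(b^*H)^\delta.
\end{equation}

Take $\pi:\tilde Y\to Y$, Galois over $\LL'$ with group $\Gamma$, such that the components $W_{kj}$ of $V^k_x$ define morphisms $\tilde Y\to\W_k$. Let $u_{kj}:\tilde Y\to B_k$ be their class maps. Let $L_{kj}$ be the divisor on $\tilde Y$ where $W_{kj}$ passes through a given general point. Then $\pi^*K_Y-\sum L_{kj}$ is numerically equivalent to an effective divisor. Numerically, $L_{kj}$ is also a quotient of the pull-back by $u_{kj}$ of the dual transform of a line bundle of class $D_k/r_k$. So $L_{kj}-r_ku_{kj}^*H_k$ is nef.

The group $\Gamma$ acts on the $\pm W_{kj}$, hence on $\mathbb R^{r_k}$ by signed permutations. Put $\varepsilon(\gamma)=\gamma\cdot(1,\dots,1)$. The subgroup fixing $\C(Y)$ has only one invariant line in $\mathbb R^{r_k}$, and this line generates the span of the $\varepsilon(\gamma)$. So that span is irreducible, say of dimension $e_k$. By Schur's lemma, the average of the matrices $\varepsilon(\gamma)\varepsilon(\gamma)^{t}$ is $r_k/e_k$ times an orthogonal projector. The conjugates of $b_k\pi$ are, up to translations, the maps $\sum_j\varepsilon_j(\gamma)u_{kj}$. Representing $H_k$ by a constant positive form, we get the pointwise inequality
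$$r_k\sum_ju_{kj}^*H_k\ \ge\ \frac{e_k}{|\Gamma|}\sum_{\gamma\in\Gamma}\gamma^*(b_k\pi)^*H_k.$$

Suppose all $e_k\ge2$, and let $\tilde H$ be the pull-back of $H$. By Lemma \ref{gen}, the map to $B/B'$ is defined over $\LL'$, so $\Gamma$ acts on $\tilde G=\pi^{-1}(G)$. The components of $\tilde G$ all have the same degree over $G$. The Khovanskii--Teissier inequality on each component gives $\gamma^*\tilde H\cdot\tilde H^{\delta-1}\ge\tilde H^\delta$. Hence $\pi^*K_G\cdot\tilde H^{\delta-1}\ge2\tilde H^\delta$ on $\tilde G$, contradicting (\ref{upper}). So some $e_k$ equals $1$, which is the assertion.
\end{proof}

\begin{Theorem}\label{basic}
For a basic variety $Y$ there is a chain $\LL=\LL_0\subset\dots\subset\LL_t=\C(Y)$ of extensions of degree at most $2$, with $t\le\dim Y$. In type (I) we have $t\le l$, and otherwise $t\le2l$. Each step adjoins a divisor $V^k$, or an unordered pair of divisors canonically attached to one.
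\end{Theorem}
\begin{proof}
By Lemma \ref{gen} we have to adjoin the active $V^k$. In type (I), use Corollary \ref{typeI}.

In type (II), first adjoin those with $Z_k\ne\emptyset$. Here $r_k\le2\le\dim B_k$, and two steps suffice: the pair $\{V^k,-V^k\}$, and then $V^k$. The remaining ones take at most one step each, by repeated use of Proposition \ref{empty}.

In type (III), Proposition \ref{two} applies to both $K^+$ and $K^-$. If $r_k=2$, then $\dim B_k=2$ and $\LL$ contains the function field of $\Sym^2\mathbb P^1$. We use the two double covers $\Sym^2C\to(\Sym^2C)/\iota\to\Sym^2\mathbb P^1$, where $\iota$ is the hyperelliptic involution.

If $r_k=1$, a conjugate of $V^k_x$ is a component of $Q_x$ pulled back from an ample divisor on $\hB_k$, with class general in $B_k$. Apart from $V^k_x$, such components can come from only one index of $K^-$. That index has just one component, for otherwise the classes of its components would vary in a curve inside a surface. So one step suffices.

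In types (II) and (III), each index has cost at most $\min\{2,\dim B_k\}$ steps, and $\dim B=\dim Y$.
\end{proof}

\subsection{The degree}

\begin{proof}[Proof of Theorem \ref{main}(i)]
\underline{Step 1}: a tower of basic varieties.

We construct abelian subvarieties $A=A_0\supsetneq A_1\supsetneq\dots\supsetneq0$ of $A=\Alb(X)$. Given $A_i$, let $X\to X_i$ be the Stein factorization of $X\to A/A_i$. Put $\Bbbk=\C(X_i)$, and let $F_i$ be the geometric generic fiber. It is of general type and of m.A.d. Since $\bar\Bbbk$ is abstractly isomorphic to $\C$, Proposition \ref{quot} gives a basic quotient $F_i\to Y_i$.

The corresponding abelian subvariety of $\Alb(F_i)$ maps with finite kernel onto an abelian subvariety $A_{i+1}\subsetneq A_i$, which is defined over $\C$ by rigidity. The induced map from $Y_i$ to $\bar A=A_i/A_{i+1}$ is generically finite. So $Y_i$ is the geometric generic fiber of $X_{i+1}\to X_i$.

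By induction and Proposition \ref{quot}(iii), $H^0(2K_X)$ spans $H^0(2K_{F_i})$. Put $\KK_i=\KK_X\cdot\C(X_i)$. By Proposition \ref{quot}(ii), $\KK_i\bar\Bbbk$ contains $\LL_{Y_i}$. By Theorem \ref{basic}, $\KK_{i+1}\bar\Bbbk$ is obtained from $\KK_i\bar\Bbbk$ in $t\le\dim Y_i$ steps of degree at most $2$. As $\Bbbk$ is algebraically closed in $\C(X)$, the degree $[\KK_{i+1}:\KK_i]$ divides $2^t$. Since $\sum\dim Y_i=n$, the map $\phi$ is generically finite and its degree divides $2^n$.

\underline{Step 2}: the bound by simple factors.

Let $\bar s$ be the number of simple factors of $\bar A$. We show $t\le2\bar s$; summing over $i$ then gives $\nu\le2s$. In types (II) and (III), the map $\Alb(F_i)\to A_i$ is an isogeny, hence so is $\Alb(Y_i)\to\bar A$. Thus $l\le\bar s$.

In type (I), let $\bar T_k\subset\bar A$ be the image of the subvariety $T_k$ of Corollary \ref{typeI}. The fibers of the maps $Y_i\to B/T_k$ have independent tangent spaces, and $Y_i\to\bar A$ is generically finite. So for every set $J$ of indices,
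\begin{equation}\label{count}
\sum_{k\in J}(c_k-1)\le\dim\sum_{k\in J}\bar T_k.
\end{equation}
Some set $J_0$ of at most $\bar s$ indices already gives the sum of all the $\bar T_k$. Then $\sum_k(c_k-1)\le\sum_{k\in J_0}c_k$, and $t\le l\le2|J_0|\le2\bar s$.

\underline{Step 3}: descent of the double covers.

The data $(Y_i,K^\pm)$ are defined over $\Bbbk$. In type (III), this holds because $\Alb(F_i)\to A_i$ is an isogeny, so that $\alpha_0$ is the restriction of a torsion line bundle on $X$. Hence $\mathrm{Gal}(\bar\Bbbk/\Bbbk)$ permutes the indices $k$.

In types (II) and (III) it fixes them, since $B_k$ is determined by its image in the constant abelian variety $\bar A$. In type (I), let $J$ be an orbit, and choose the $T_k$, $k\in J$, conjugate to each other. They have the same dimension $c\ge2$ and the same image in $\bar A$. By (\ref{count}), $|J|(c-1)\le c$, so $|J|\le2$.

Thus all indices are fixed over a Galois extension $\Bbbk'/\Bbbk$ whose group is a $2$-group. The chain of Theorem \ref{basic} descends to $\Bbbk'$. So $\KK_{i+1}$ lies in a tower of quadratic extensions of $\KK_i$. Consequently the Galois closure of $\C(X)/\KK_X$ has a $2$-group as its Galois group, and $\C(X)/\KK_X$ is itself a tower of quadratic extensions.
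\end{proof}

\subsection{The involutions}

\begin{Lemma}\label{inv}
Let $\sigma$ be a birational involution of $X$ with $\phi\sigma=\phi$, and $h$ a $\sigma$-invariant morphism from $X$ to an abelian variety. Then $\sigma$ preserves each component $F$ of a general fiber of $h$, and acts on $H^0(2K_F)$ by a scalar.
\end{Lemma}
\begin{proof}
The morphism $h$ factors through the canonical model of $X$ \cite{BCHM}, on which $\sigma$ is regular. Kawamata--Viehweg vanishing on that model shows that $h_*\omega_X^2$ is $IT^0$, and hence so are its two eigensheaves. Since $\sigma$ acts on $H^0(2K_X)$ by a scalar, one of them has no sections, and is therefore zero. So $\sigma$ acts by a scalar on the sum of the nonzero spaces $H^0(2K_F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and (iii)]
By Step 3, every proper subfield of $\C(X)$ containing $\KK_X$ is fixed by a nontrivial involution. If $h$ is generically finite, Lemma \ref{inv} shows that no such involution preserves $h$. This proves (ii).

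If $\phi$ is not birational, take a nontrivial involution $\sigma$ with $\phi\sigma=\phi$. If $\sigma$ acts as $-1$ on $1$-forms, take $F=X$. Otherwise $a+a\sigma$ is a nonconstant invariant morphism. Apply Lemma \ref{inv} to it, and repeat on the generic fiber of its Stein factorization. The construction depends only on $\sigma$, so at each stage it defines a fibration of $X$. The fiber dimension drops, so the process ends with the required fibration. The converse holds because $|2K_X|$ restricts to a subsystem of $|2K_F|$.
\end{proof}

\subsection{An example and remarks}

\begin{proof}[Proof of Theorem \ref{counter}]
Let $C$ have genus $2$. Let $D'\to D$ be a connected \'etale double cover with involution $j$, where $g(D)\ge3$. Put
$$X=(C\times C\times D')/\langle\tau\rangle,\qquad\tau(x_1,x_2,z)=(x_2,x_1,jz).$$
The action is free, so $X$ is smooth and $K_X$ is ample. The natural map $X\to J(C)\times D$ is generically finite, so $X$ has m.A.d. A variety of dimension $d\geq2$ mapping onto a curve of genus at least $2$ has infinite $V^{d-1}(\omega)$, so $X$ is not primitive. We have
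$$H^0(2K_X)=\big(\Sym^2H^0(2K_C)\otimes H^0(2K_D)\big)\oplus\big(\textstyle\bigwedge^2H^0(2K_C)\otimes H^0(2K_{D'})^-\big).$$
The first summand generates the function field of $\Sym^2\mathbb P^1\times D$. With the second we obtain that of $(\mathbb P^1\times\mathbb P^1\times D')/\langle\tau\rangle$. This is the fixed field of the dihedral group of order $8$ generated by $\tau$ and the two hyperelliptic involutions. As $\langle\tau\rangle$ is not normal in it, $\phi$ has degree $4$ and is not Galois.

Suppose $X$ is fibered by primitive varieties $F$ with non-birational bicanonical map. Either $F$ is a curve of genus $2$, or $\dim F\ge2$. In neither case can $F$ dominate $D$, so it lies in a fiber $C\times C$. This surface is not primitive, so $F$ has genus $2$. As $\mathrm{Aut}(C)$ is finite, the only moving curves of genus $2$ on $C\times C$ belong to the two rulings. The fibration would thus select one ruling on each general fiber of $X\to D$. But monodromy exchanges the two rulings, a contradiction.

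For $n>3$, the same argument applies to the product of $X$ with $n-3$ curves of genus $3$.
\end{proof}

We end with three remarks.

(1) The coefficient $2$ in $\nu\le2s$ cannot be lowered. Take $D'\to D$ \'etale with group $(\mathbb Z/2)^t$, and let this group act on $(C\times C)^t$ by the $t$ exchanges. If $J(C)$ and $J(D)$ are simple, the quotient of $(C\times C)^t\times D'$ has $s=t+1$ and $\nu=2t$.

(2) Suppose $\Alb(X)$ is simple and $n\ge3$. Then $X$ is basic of type (I) or (II), with $l\le1$. In type (II), $Z_1$ is finite and misses the origin, and the argument for $c\ge3$ in Proposition \ref{nonempty} needs only $N\ge2$. So $\deg\phi\le2$, and the involution induces $-1$ on $1$-forms, as expected in \cite[Sec. 4.5]{Zh}.

(3) We do not classify the fibers $F$ in Theorem \ref{main}(iii). The theorem reduces the birationality problem for all varieties of general type and m.A.d. to that classification.

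\section{Appendix: An inequality for the irregularity}

For $\chi=1$ the following is a theorem of Hacon and Pardini \cite{HP}. We follow their induction.

\begin{Theorem}\label{ineq}
If $G$ has m.A.d. and $\rho=\chi(\omega_G)>0$, then $q(G)\le(\rho+1)\dim G$.
\end{Theorem}
\begin{proof}
Let $g:G\to B$ be induced by a quotient of $\Alb(G)$, and put $S=g(G)$. We prove $\dim B\le(\rho+1)\dim S$ by induction on $\dim S$, the case $\dim S=0$ being trivial. For a general torsion point $\beta\in\Pic^0(G)$, the sheaf $\G=g_*(\omega_G\otimes\beta)$ is GV and torsion free on $S$, and $\chi(\G)=\rho$ (\cite[Thm. 2.2, Cor. 2.3]{HP}).

Suppose $\G$ is not $IT^0$. The inequality $\chi(\G)\ge\min_{i>0}\{\mathrm{codim}\,V^i(\G)-i\}$ of \cite[Thm. 3.3]{PP2} gives $i\geq1$ and a component of $V^i(\G)$ of codimension at most $i+\rho$. It is a translate of the dual of a quotient $B'$ of $B$. The image of $S$ in $B'$ has dimension at most $\dim S-i$ (\cite[Lemma 3.3]{HP}). By induction,
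$$\dim B\le(\rho+1)(\dim S-i)+i+\rho\le(\rho+1)\dim S.$$

Suppose $\G$ is $IT^0$, so that $\widehat\G$ is a vector bundle of rank $\rho$. Let $\Sigma$ be the set of $p\in B$ with $H^0(\det\widehat\G\otimes\PP_p)\ne0$. Wedging sections given by (\ref{hom}) shows that $\Sigma$ contains the sum of $\rho$ general points of $S$. Since $\Sigma$ is a translate of an abelian subvariety and $S$ generates $B$, we get $\Sigma=B$. On the other hand, $\det\widehat\G$ is a direct summand of $\widehat\G^{\otimes\rho}$, the transform of the $\rho$-fold convolution of $\G$. So $\Sigma$ lies in the sum of $\rho$ copies of $S$, and $\dim B\le\rho\dim S$.
\end{proof}

\end{document}
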